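\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{open}[theorem]{Open Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aw}{\mathcal{A}_{\mathrm{w}}}
\newcommand{\NS}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\mom}{\mathfrak{m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Universal forces and uniform global attractors]{Universal forces and uniform global attractors for the 3D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
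Given an arbitrarily large ball of a high-order Sobolev space and an arbitrarily short time interval, we construct one force in the energy class under which any two points of the ball are joined by a Leray-Hopf solution of the 3D Navier-Stokes equations. The force does not depend on the two points, and the solutions satisfy the energy equality. Consequently, for a time-periodic force the weak uniform global attractor can contain the whole ball, and complete trajectories can visit its points in any order. We also show that for a dense set of time-periodic forces every finite energy datum has a Leray-Hopf solution that coincides with a complete trajectory after a uniformly bounded time. For these solutions the weak attractor is strong, with no regularity assumption. The method is to let the non-uniqueness at many small unstable vortices play the role of a control.
\end{abstract}

\maketitle

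\section{Introduction}

The weak global attractor of the 3D Navier-Stokes equations (NSE) was introduced by Foias and Temam \cite{FT87} in order to describe the long time behavior of Leray-Hopf solutions without knowing that they are unique. Cheskidov and Lu \cite{CL14} obtained the existence and the structure of its nonautonomous counterpart, the weak uniform global attractor $\Aw$, for any fixed translation bounded force; see \cite{CV02} for the approach through a symbol space. Two questions are basic to this theory: how large is $\Aw$, and does it attract in the energy norm? The classical answers are conditional. Invariant sets that are bounded in $H^1$ have finite dimension \cite{CFT85}, and the attractor is strong if the complete trajectories are strongly continuous \cite{B97, R06, CF06, CL14}. In this paper we give unconditional results on both questions for time-periodic forces. They follow from a flexibility theorem for Leray-Hopf solutions with a fixed force.

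It is now known that Leray-Hopf solutions need not be unique. Following the program of Jia and \v{S}ver\'ak \cite{JS15} and using an unstable vortex of Vishik \cite{V18}, Albritton, Bru\'e and Colombo \cite{ABC22} found two solutions with the same force and zero initial datum. They transferred this example to the torus in \cite{ABC23}, where they also note that it can be centered at finitely many points. Forces with non-unique solutions are dense \cite{HZZ23}, and non-uniqueness without a force is the subject of \cite{HWY25, HQSZ26}. These results show that solutions can branch, but do not allow one to prescribe where the branches go. Outside the Leray-Hopf class much more is true: Buckmaster, Colombo and Vicol \cite{BCV22} glue any two strong solutions by convex integration. Their solutions are not known to have finite dissipation, and the theory of attractors does not apply to them.

Our goal is a gluing theorem inside the Leray-Hopf class. The energy inequality restricts such a theorem to bounded sets of states. Given $T>0$ and $M>0$, we construct a single force $h\in L^2(0,T;V')$ such that, for all divergence-free $u_0,u_1$ of zero mean with
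\[
\|u_0\|_{H^m}\le M,\qquad \|u_1\|_{H^m}\le M,
\]
the NSE with the force $h$ has a Leray-Hopf solution with $u(0)=u_0$ and $u(T)=u_1$. Here $m$ is an absolute constant. Outside a set of times of small measure the solution can even be kept uniformly close to a prescribed path. We call such a force universal. Unlike in control theory, the force is chosen before the two states, and all the steering is done by choosing among the solutions of one equation.

Let us describe the contents. Section \ref{s:LH} recalls the facts about Leray-Hopf solutions and $\Aw$ that we need.

Section \ref{s:vortex} concerns the linearization at the vortex of \cite{ABC22}, whose instability is the only deep result that we use. We switch the vortex off after a finite time in such a way that the unstable mode exerts a nonzero force dipole on the surrounding fluid. The amplitude of this mode is not determined by the initial datum or by the force. We also solve the linearized equation for sources that are much larger near the singular time than the unstable mode. This is what allows us to place the vortex in an arbitrary bounded flow.

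In Section \ref{s:approx} we arrange small copies of the vortex on a space-time lattice. Their dipoles average to an arbitrary prescribed stress, much as the stresslets of small particles produce the bulk stress of a suspension \cite{Ba70}. Treating the error of a path as a stress to be cancelled is an idea from convex integration \cite{DS09}, and generating large scale forces from small scale interactions is familiar from \cite{AS05}.

In Section \ref{s:exact} we remove the remaining error on a sequence of shrinking intervals, alternating active and passive phases as in the method of Lebeau and Robbiano \cite{LR95}. This gives a local gluing theorem with an arbitrarily small force (Theorem \ref{t:local}) and the existence of universal forces (Theorem \ref{t:main}), which is our main result.

Section \ref{s:attr} contains the consequences for attractors. For a periodic universal force, $\Aw$ contains the given ball of $H^m$, and every sequence of points of the ball is the sequence of values of a complete trajectory at multiples of the period (Theorem \ref{t:shift}). Moreover, any periodic or steady force can be perturbed slightly so that from every initial datum some Leray-Hopf solution merges with a complete trajectory in bounded time (Theorem \ref{t:merge}). We do not prove that all Leray-Hopf solutions are attracted strongly, and our forces are time-dependent and not smooth. The questions that remain are stated in Section \ref{s:OP}.

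\section{Leray-Hopf solutions}\label{s:LH}

\subsection{Weak uniform global attractor}
By scaling we take the viscosity equal to one and work on $\T^3=\R^3/\mathbb Z^3$. Let $H$ and $V$ be the spaces of divergence-free fields of zero mean in $L^2$ and $H^1$, let $\PP$ be the Leray projector, and let $\|\cdot\|_p$ be the $L^p$ norm in space. The NSE with a force $g\in L^2_{\mathrm{loc}}(\R;V')$ is
\begin{equation}\label{NSE}
\NS(u):=\partial_tu-\Delta u+\PP\dv(u\otimes u)=g.
\end{equation}

\begin{definition}
A Leray-Hopf solution on an interval $J$ is a weakly continuous function $u:J\to H$ in $L^2_{\mathrm{loc}}(J;V)$ that solves \eqref{NSE} in the sense of distributions and satisfies
\begin{equation}\label{EI}
\|u(t)\|_2^2+2\int_s^t\|\nabla u\|_2^2\le\|u(s)\|_2^2+2\int_s^t\langle g,u\rangle
\end{equation}
for almost every $s\in J$ and all $t\ge s$ in $J$. A complete trajectory is a Leray-Hopf solution on $\R$ that is bounded in $H$.
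\end{definition}

Every datum in $H$ has a global Leray-Hopf solution for which \eqref{EI} also holds from the initial time. A solution with this extra property can be appended to any Leray-Hopf solution that ends at its initial value, and the result is a Leray-Hopf solution. For a fixed force, a sequence of Leray-Hopf solutions bounded in $L^\infty(J;H)$ has a subsequence that converges to a Leray-Hopf solution, weakly in $L^2_{\mathrm{loc}}(J;V)$ and weakly in $H$ at every time.

If $g$ is translation bounded in $L^2_{\mathrm{loc}}(\R;V')$, there is an absorbing ball $X\subset H$ whose radius depends only on the translation bound. The set $\Aw$ is the minimal weakly closed set that attracts the solutions in $X$ weakly and uniformly in the initial time. The translates of a periodic force form a compact family, so in that case \cite[Sections 5 and 6]{CL14} gives
\begin{equation}\label{Aw}
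\Aw=\{u(t):\ t\in\R,\ u\text{ is a complete trajectory}\}.
\end{equation}

We call $u$ an \emph{$L^4$-solution} on a compact interval $J$ if it solves \eqref{NSE} and belongs to $C(J;H)\cap L^4(J\times\T^3)$. Then $\dv(u\otimes u)\in L^2(J;V')$. By the theory of the linear Stokes system, $u\in L^2(J;V)$ and \eqref{EI} is an equality for all $s\le t$. For the same reason, a solution in $C([0,\tau);H)\cap L^4((0,\tau)\times\T^3)$ extends to an $L^4$-solution on $[0,\tau]$. Clearly $L^4$-solutions can be concatenated.

\subsection{Bounded solutions}
We write $a\odot b=a\otimes b+b\otimes a$, and $F^\circ$ for the traceless part of a matrix $F$. Put
\[
\D F(t)=-\int_0^te^{(t-s)\Delta}\PP\dv F(s)\,ds,
\]
and note that $\D F=\D F^\circ$. On $\R^3$ the operator $e^{t\Delta}\PP\dv$ is the convolution with a derivative $K$ of the Oseen kernel, and
\begin{equation}\label{oseen}
|\nabla^j\partial_t^lK(x,t)|\le C_{j,l}\,(|x|+\sqrt t)^{-4-j-2l}.
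\end{equation}
The same convolution gives the operator on $\T^3$ if fields on $\T^3$ are regarded as periodic fields on $\R^3$. In both settings, for bounded $t$ and $1\le p\le q\le\infty$,
\begin{equation}\label{LpLq}
\|e^{t\Delta}\|_{L^p\to L^q}+t^{1/2}\|e^{t\Delta}\PP\dv\|_{L^p\to L^q}\le Ct^{-\frac32(\frac1p-\frac1q)}.
\end{equation}
In particular, a bounded datum and a bounded force give a local bounded solution of \eqref{NSE}, which continues as long as it stays bounded.

We use Gronwall's inequality in the following form. Let $\phi\ge0$ be bounded on $[0,\tau]$, $\tau\le1$, let $\mu\ge0$, and assume that
\begin{equation}\label{gronwall}
\phi(t)\le a+C\int_0^t\frac{1+\mu(s)}{\sqrt{t-s}}\,\phi(s)\,ds,\qquad C\sup_t\int_0^t\frac{\mu(s)}{\sqrt{t-s}}\,ds\le\frac14.
\end{equation}
Then $\phi\le C'a$, where $C'$ depends only on $C$. To see this, estimate the supremum of $e^{-Lt}\phi(t)$ for a large $L$.

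\begin{definition}
Let $M\ge1$. A triple $(v,g,S)$ is $M$-admissible on $J$ if $v\in C(J;H)$, $g\in L^\infty(J;H)$, $|v|\le M$ and $|g|\le M$ pointwise, $S$ is a bounded field of symmetric matrices, and
\[
\NS(v)=g+\PP\dv S.
\]
\end{definition}

For $e\in H$ the symmetric matrix $\mathcal Se=\nabla\Delta^{-1}e+(\nabla\Delta^{-1}e)^T$ satisfies
\begin{equation}\label{antidiv}
\dv\mathcal Se=e,\qquad\|\mathcal Se\|_\infty\le C\|e\|_\infty.
\end{equation}
Thus any sufficiently smooth path $v$ in $H$ is part of an admissible triple.

\begin{lemma}\label{l:stab}
There are $c,C>0$ depending only on $M$ with the following property. Let $(v,g,S)$ be $M$-admissible on $[0,\tau]$, $\tau\le1$, let $e\in H$, and assume $\|e\|_\infty+\sup|S|\le c$. Then \eqref{NSE} has a bounded solution $u$ on $[0,\tau]$ with $u(0)=v(0)+e$, and
\[
\|u(t)-v(t)\|_\infty\le C\min\{\|e\|_\infty,\ t^{-3/2}\|e\|_1\}+C\sup|S|.
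\]
\end{lemma}

\begin{proof}
The difference $w=u-v$ satisfies
\[
w=e^{t\Delta}e+\D(S+v\otimes w+w\otimes u).
\]
As long as $\|w\|_\infty\le1$, Gronwall's inequality gives $\|w\|_\infty\le C(\|e\|_\infty+\sup|S|)$. For small $c$ the solution therefore exists on $[0,\tau]$ and obeys this bound. Now regard the equation as a linear one with bounded coefficients $u,v$. The part of $w$ generated by $S$ is at most $C\sup|S|$. The part $w'$ generated by $e$ satisfies $\|w'(t)\|_p\le C\|w'(s)\|_p$ for $s<t$ by Gronwall's inequality. Hence $\|w'(t)\|_q\le C(t-s)^{-3/8}\|w'(s)\|_p$ when $1/p-1/q=1/4$, by \eqref{LpLq}. Four such steps lead from $L^1$ to $L^\infty$.
\end{proof}

\section{Unstable vortex}\label{s:vortex}

In this section the space domain is $\R^3$. The following is \cite[Theorem 1.3]{ABC22}. For the size of the eigenvalue, see \cite[Theorem 2.1]{ABC23} and the sentence after it.

\begin{theorem}[Albritton, Bru\'e, Colombo]\label{t:ABC}
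There exist a divergence-free field $\bar U\in C_c^\infty(\R^3)$, a number $\lambda\in\mathbb C$ with $\operatorname{Re}\lambda>1$, and a nonzero complex divergence-free field $\eta\in\bigcap_kH^k(\R^3)$, such that
\[
\lambda\eta-\tfrac12(1+x\cdot\nabla)\eta-\Delta\eta+\PP(\bar U\cdot\nabla\eta+\eta\cdot\nabla\bar U)=0.
\]
\end{theorem}

Let $\bar u(x,t)=t^{-1/2}\bar U(x/\sqrt t)$. Let $\zeta^0$ be the real or the imaginary part of $t^{\lambda-1/2}\eta(x/\sqrt t)$, chosen so that $\zeta^0(\cdot,1/4)\ne0$. It solves the NSE linearized at $\bar u$ and tends to zero in $L^2\cap L^\infty$ as $t\to0$. Hence $\zeta^0=\D(\bar u\odot\zeta^0)$.

\begin{definition}
A vortex is a smooth divergence-free field $U$ on $\R^3\times(0,1]$ with bounded support that vanishes near $t=1$ and equals a rotated copy of $\bar u$ for $t\le1/4$.
\end{definition}

A vortex satisfies, for some $R$ and $C$,
\begin{equation}\label{Ubound}
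\begin{gathered}
\operatorname{supp}U(t)\subset\{|x|\le R\sqrt t\},\qquad |U|\le Ct^{-1/2},\\
|\partial_tU-\Delta U+\dv(U\otimes U)|\le Ct^{-3/2}.
\end{gathered}
\end{equation}
For $0<\gamma<1/4$ let $\XX$ be the space of continuous vector fields on $\R^3\times(0,1]$ with finite norm $\|w\|_\XX=\sup t^\gamma|w(x,t)|$. Define
\[
\K w=\D(U\odot w),\qquad\mom(w)=\int_0^1\!\!\int_{\R^3}(U\odot w)^\circ\,dx\,dt.
\]
We call $\mom(w)$ the dipole of $w$. We have
\begin{equation}\label{Kbound}
t^\gamma(1+|x|)^4|\K w(x,t)|+|\mom(w)|\le C\sup_{|y|\le R,\ 0<s\le1}s^\gamma|w(y,s)|.
\end{equation}
For $|x|\le2R$ this follows from $\int_0^t(t-s)^{-1/2}s^{-1/2-\gamma}ds=Ct^{-\gamma}$, and for $|x|>2R$ from \eqref{oseen}. Similarly,
\begin{equation}\label{bilinear}
\|\D(w\otimes w')\|_\XX\le C\|w\|_\XX\|w'\|_\XX.
\end{equation}

\begin{lemma}\label{l:inverse}
There is $\gamma\in(0,1/4)$ such that for every vortex there is a bounded linear operator $\mathcal T:\XX\to\XX$ with $\mathcal Tf=\K(f+\mathcal Tf)$ for all $f\in\XX$.
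\end{lemma}

\begin{proof}
We may assume that $U=\bar u$ for $t\le1/4$. We have to solve
\begin{equation}\label{lin}
\partial_tz-\Delta z+\PP\dv(\bar u\odot z)=-\PP\dv(\bar u\odot f)
\end{equation}
on $(0,1/4]$. This equation is well posed forward from any positive time in the space $L^2_\sigma$ of divergence-free square integrable fields. For $f=0$ define $\mathcal M$ on $L^2_\sigma$ by $\mathcal M\,z(\cdot,1)=2z(2\,\cdot,4)$.

By Duhamel's formula, $\mathcal M$ is the sum of the rescaled heat operator, whose norm is at most $2^{-1/2}$, and a bounded linear function of $\bar u\odot z\in L^2(\R^3\times(1,4))$. For bounded $z(1)$ the solution is bounded in $L^2(1,4;H^1)\cap H^1(1,4;H^{-1})$. Since $\bar u$ has bounded support for $t\le4$, the second summand is compact by the Aubin-Lions lemma. Therefore the spectrum of $\mathcal M$ outside the unit disc is finite. Choose $\gamma\in(0,1/4)$ so that the circle of radius $\rho=2^{1-2\gamma}$ misses the spectrum. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the inside and the outside of this circle. They are real, and there are $\rho_-<\rho<\rho_+$ with
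\[
\|\mathcal M^j\Pi_-\|\le C\rho_-^j,\qquad\|\mathcal M^{-j}\Pi_+\|\le C\rho_+^{-j},\qquad j\ge0.
\]

Let $\|f\|_\XX\le1$. The field $z^{(n)}(x,t)=2^nz(2^nx,4^nt)$ has to solve \eqref{lin} with $f$ replaced by $2^nf(2^nx,4^nt)$, which is $O(\rho^n)$ for $1/4\le t\le4$. So, in terms of $z_n=z^{(n)}(1)$, equation \eqref{lin} becomes
\[
z_{n+1}=\mathcal Mz_n+e_n,\qquad n\le-2,
\]
where $e_n$ depends linearly on $f$ and $\|e_n\|_2\le C\rho^n$. A solution is
\[
z_n=\sum_{k<n}\mathcal M^{n-1-k}\Pi_-e_k-\sum_{n\le k\le-2}\mathcal M^{n-1-k}\Pi_+e_k,\qquad n\le-1,
\]
and it satisfies $\|z_n\|_2\le C\rho^n$. Hence $\|z^{(n)}(t)\|_2\le C\rho^n$ on $[1/4,4]$ for $n\le-2$. Using Duhamel's formula and \eqref{LpLq} from $L^2$ to $L^4$ and then from $L^4$ to $L^\infty$, we get $|z^{(n)}|\le C\rho^n$ on $[1,4]$. This says that $|z|\le Ct^{-\gamma}$. Also $\|z(t)\|_2\to0$ as $t\to0$, so $z=\K(f+z)$ on $(0,1/4]$. On $[1/4,1]$ the field $U$ is bounded, and we solve this linear equation forward in $L^\infty$. Set $\mathcal Tf=z$.
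\end{proof}

From now on $\gamma$ is fixed.

\begin{lemma}\label{l:dipole}
There are vortices $U_1,\dots,U_5$ and fields $\zeta_1,\dots,\zeta_5\in\XX$ such that $\zeta_j=\K_j\zeta_j$ and the dipoles $\Gamma_j=\mom_j(\zeta_j)$ form a basis of the traceless symmetric matrices. Here $\K_j$ and $\mom_j$ correspond to $U_j$.
\end{lemma}

\begin{proof}
The rotation group acts irreducibly on the five-dimensional space of traceless symmetric matrices. So it suffices to find one vortex and one $\zeta=\K\zeta$ with $\mom(\zeta)\ne0$, and to take rotated copies.

Let $U^0=\chi(t)\bar u$, where $0\le\chi\le1$ is smooth, equals one for $t\le1/4$, and vanishes for $t\ge1/4+\kappa$. Continue $\zeta^0$ past $t=1/4$ as the solution $\zeta$ of the equation linearized at $U^0$. As $\kappa\to0$, $\zeta(1/4+\kappa)\to\zeta^0(1/4)$ in $L^2$. Fix $\kappa<1/4$ with $\zeta(1/4+\kappa)\ne0$. Afterwards $\zeta$ solves the heat equation, so $\zeta(t)$ is a nonzero element of $L^2$ for $1/2\le t\le1$.

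We claim that $\iint(W\odot\zeta)^\circ\ne0$ for some divergence-free $W\in C_c^\infty(\R^3\times(1/2,1))$. Otherwise $\curl(B\zeta)=0$ on this time interval for every constant traceless symmetric matrix $B$. Taking $B=\operatorname{diag}(1,-1,0)$ shows that the first two components of $\zeta$ do not depend on $x_3$. They are square integrable, so they vanish. Permuting the coordinates gives $\zeta=0$, a contradiction.

For the vortex $U^0+sW$ the continuation of $\zeta^0$ equals $\zeta$ up to $t=1/2$ and is $\zeta+O(s)$ in $L^\infty$ afterwards. Its dipole is
\[
\iint(U^0\odot\zeta)^\circ+s\iint(W\odot\zeta)^\circ+O(s^2),
\]
which is nonzero for some small $s$.
\end{proof}

\section{Approximate tracking}\label{s:approx}

In this section $M\ge1$ is fixed and constants depend only on $M$. There are three parameters: a lattice spacing $d$, a bound $A$ for the stress, and the size $r$ of the vortices. They are related by
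\begin{equation}\label{param}
1/d\in\mathbb N,\qquad d^{34}\le A\le M,\qquad r^{39/10}=Ad^5.
\end{equation}
We always assume that $d$ is sufficiently small in terms of $M$. Note that
\begin{equation}\label{param2}
d^{10}\le r\le Cd^{50/39},\qquad r^{1/10}\le Cd^{1/8},\qquad r^{9/5}d^{-2}\le Cd^{1/8}.
\end{equation}

\subsection{One burst}
Divide $\T^3$ into cubes $q$ of side $d$. In each cube fix five sites at distance at least $d/6$ from each other and from $\partial q$, and give them the types $j=1,\dots,5$. Let $j(y)$ be the type of a site $y$. The \emph{burst} is the periodic field
\begin{equation}\label{burst}
U(x,t)=\sum_y\frac1r\,U_{j(y)}\Big(\frac{x-y}r,\frac t{r^2}\Big),\qquad0<t\le r^2.
\end{equation}
The summands have disjoint supports, each inside its own cube, and they satisfy \eqref{Ubound} around their sites. Also $U(t)\to0$ in $H$ as $t\to0$, and $U=0$ near $t=r^2$.

For each summand the field in the second line of \eqref{Ubound} has zero mean. By the Poincar\'e inequality on the $5d^{-3}$ disjoint balls of radius $R\sqrt t$,
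\begin{equation}\label{cost}
\begin{gathered}
\|\NS(U)(t)\|_{V'}^2+\|U(t)\|_4^4\le Cd^{-3}t^{-1/2},\\
\|\NS(U)(t)\|_2\le Cd^{-3/2}t^{-3/4}.
\end{gathered}
\end{equation}
The next lemma says that the dipole produced in each cube can be chosen freely, with no change of the force or of the initial datum.

\begin{lemma}\label{l:burst}
Let $b_0\in H$ and $g\in L^\infty(0,r^2;H)$ satisfy $|b_0|\le M+1$ and $|g|\le M$. For each cube $q$ let $Z_q$ be a traceless symmetric matrix with $|Z_q|\le2Ad^5$. Then there is a field $b$ with $b(0)=b_0$ such that $U+b$ is an $L^4$-solution on $[0,r^2]$ with the force $g+\NS(U)$, and
\begin{equation}\label{bbound}
|b|\le Cr^{-1/10}(t/r^2)^{-\gamma},\qquad\Big|\int_0^{r^2}\!\!\int_q(U\odot b)^\circ\,dx\,dt-Z_q\Big|\le Cr^4.
\end{equation}
\end{lemma}

\begin{proof}
Define $\alpha_y$ by $Z_q=r^3\sum_{y\in q}\alpha_y\Gamma_{j(y)}$. Then $\alpha:=\max|\alpha_y|\le Cr^{9/10}$. We replace $b(x,t)$ by $rb(rx,r^2t)$ and keep the notation. The time interval is now $(0,1]$, and the sites form a periodic subset of $\R^3$ with separation at least $\ell=d/(6r)$. Let $\K_y,\mathcal T_y,\mom_y,\zeta_y$ be the objects of Section \ref{s:vortex} for the vortex $U_{j(y)}$ translated to $y$. The equation for $b$ is
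\begin{equation}\label{beq}
b=f_0+\sum_y\K_yb+\D(b\otimes b),
\end{equation}
where $f_0$ solves the heat equation with the rescaled datum and force. Thus $\|f_0\|_\XX\le3Mr$.

For a periodic $f\in\XX$ put
\[
z_y=\mathcal T_yf+\alpha_y\zeta_y,\qquad\hat z_y=\sum_{y'\ne y}z_{y'},\qquad b=f+\sum_yz_y.
\]
Then $z_y=\K_y(f+z_y)$, so \eqref{Kbound} gives
\[
|z_y|\le C(\|f\|_\XX+\alpha)\,t^{-\gamma}(1+|x-y|)^{-4}.
\]
Summing over the sites, we find $\|b\|_\XX\le C(\|f\|_\XX+\alpha)$ and
\begin{equation}\label{zhat}
t^\gamma|\hat z_y|\le C\ell^{-4}(\|f\|_\XX+\alpha)\qquad\text{for }|x-y|\le R.
\end{equation}
Since $\K_yb=z_y+\K_y\hat z_y$, equation \eqref{beq} is equivalent to
\begin{equation}\label{feq}
f=f_0+\sum_y\K_y\hat z_y+\D(b\otimes b).
\end{equation}
By \eqref{Kbound}, \eqref{bilinear} and \eqref{zhat}, the right side has norm at most
\[
3Mr+C\ell^{-4}(\|f\|_\XX+\alpha)+C(\|f\|_\XX+\alpha)^2.
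\]
Here $\ell^{-4}\alpha\le CAd\,r=o(r)$ by \eqref{param}, and $\alpha^2=o(r)$. Hence the right side of \eqref{feq} maps the ball $\|f\|_\XX\le4Mr$ to itself. Its Lipschitz constant there is at most $C(\ell^{-4}+r^{9/10})<1$, so \eqref{feq} has a periodic solution. For this solution $\|b\|_\XX\le Cr^{9/10}$ and
\[
\mom_y(b)=\alpha_y\Gamma_{j(y)}+\mom_y(f+\mathcal T_yf+\hat z_y)=\alpha_y\Gamma_{j(y)}+O(r).
\]
Scaling back multiplies the dipoles by $r^3$ and gives \eqref{bbound}. Since $\gamma<1/4$, both $b$ and $U$ are in $L^4$. So $U\odot b+b\otimes b$ is square integrable, and \eqref{beq} shows that $b\in C([0,r^2];H)$ and $b(0)=b_0$.
\end{proof}

\subsection{A sequence of bursts}
For a force on an interval $J$ write
\[
\|h\|_J=\|h\|_{L^2(J;V')}+\|h\|_{L^1(J;H)}.
\]

\begin{theorem}\label{t:approx}
Assume \eqref{param}, and let $J=[0,\tau]$ with $d^2\le\tau\le1$. There exist an open set $E\subset(0,\tau)$ with $|E|\le Cd^{1/8}\tau$ and a force $h$ that vanishes outside $E$ and satisfies $\|h\|_J\le Cr^{1/2}d^{-7/2}$, with the following property. For every $M$-admissible triple $(v,g,S)$ on $J$ with $|S|\le A$ there is an $L^4$-solution $u$ with the force $g+h$ such that $u(0)=v(0)$ and
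\begin{align}
\|u(t)-v(t)\|_\infty&\le Cd^{1/8}\qquad\text{for }t\in J\setminus E,\label{a1}\\
\|u(\tau)-v(\tau)\|_1&\le CAd^{1/8},\label{a2}\\
\int_J\|u\|_4^4\,dt&\le C(\tau+rd^{-5}).\label{a3}
\end{align}
\end{theorem}

\begin{proof}
Choose $\theta\in[d^2,2d^2]$ such that $\tau/\theta$ is an integer, and put $t_k=k\theta$. Start a copy of the burst \eqref{burst} at each $t_k<\tau$. Let $U$ now denote the sum of these copies, each extended by zero, and put
\[
h=\NS(U),\qquad E=\bigcup_{t_k<\tau}(t_k,t_k+r^{9/5}).
\]
There are at most $\tau d^{-2}$ bursts, so the bounds for $E$ and $h$ follow from \eqref{param2} and \eqref{cost}. Neither $E$ nor $h$ depends on $(v,g,S)$.

\emph{Step 1: construction.} We look for $u=U+b$ with $b=v+w$ and $w(0)=0$. Suppose that $u$ is defined up to $t_k$ and that
\begin{equation}\label{ind}
\|w(t_i)\|_\infty\le1,\qquad i\le k.
\end{equation}
Apply Lemma \ref{l:burst} at the time $t_k$ with
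\[
Z_q=-\int_{t_k}^{t_{k+1}}\!\!\int_qS^\circ\,dx\,dt.
\]
From $t_k+r^2$ on, continue $u$ as a bounded solution with the force $g$ for as long as possible, up to $t_{k+1}$. The estimates below hold on the whole interval on which $u$ has been defined, with constants independent of $k$. They will show that $u$ reaches $t_{k+1}$ and that \eqref{ind} persists.

Put $F=U\odot b$. Subtracting the equations for $b$ and $v$ gives
\begin{equation}\label{split}
w=w^0+w^1,\qquad w^0=\D(F+S),\qquad w^1=\D(v\odot w+w\otimes w).
\end{equation}

\emph{Step 2: the dipoles cancel the stress.} For $t\in(t_i,t_{i+1}]$ let $\sigma=t-t_i$ and
\[
\mu(t)=r^{-1/10}\min\{(\sigma/r^2)^{-\gamma},(\sigma/r^2)^{-2}\},\qquad\omega(t)=d^2(r^2+\sigma)^{-1/2}.
\]
We claim that
\begin{equation}\label{w0}
\|w^0(t)\|_\infty\le C\big(Ad^{1/8}+\mu(t)\big),\qquad\|w^0(t)\|_1\le CA\big(d^{1/8}+\omega(t)\big).
\end{equation}

Let $G=(F+S)^\circ$, and consider first a cell $Q=q\times(t_l,t_{l+1})$ with $l\le i-2$. By \eqref{Ubound}, \eqref{bbound} and \eqref{param},
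\[
\int_Q|F|\le Cr^{39/10},\qquad\int_Q|G|\le CA|Q|,\qquad\Big|\int_QG\Big|\le Cr^4\le Cr^{1/10}A|Q|.
\]
For $(y,s)\in Q$ the quantity $\varrho=|x-y|+\sqrt{t-s}$ is at least $d$ and varies by a bounded factor. By \eqref{oseen}, $K(x-y,t-s)$ oscillates on $Q$ by at most $Cd\varrho^{-5}$. Hence all these cells and their periodic copies together contribute to $|w^0(x,t)|$ at most
\[
CA\int_0^{t-\theta}\!\!\int_{\R^3}\big(r^{1/10}\varrho^{-4}+d\varrho^{-5}\big)\,dy\,ds\le CA\big(r^{1/10}+d\log(1/d)\big)\le CAd^{1/8}.
\]

It remains to treat the last two steps, $l=i-1$ and $l=i$. There $S$ contributes at most $CA\sqrt\theta\le CAd$. Let $F_l$ be the part of $F$ due to the burst at $t_l$, and let $s=t-t_l\le2\theta$. We have
\[
|F_l(x,t_l+s')|\le Cr^{-11/10}(s'/r^2)^{-1/2-\gamma}.
\]
Hence $|\D F_l(t)|\le Cr^{-1/10}(s/r^2)^{-\gamma}$ if $s\le2r^2$. If $2r^2\le s\le2\theta$, then \eqref{oseen} and the separation of the sites give
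\[
|\D F_l(x,t)|\le Cr^{39/10}\sum_y(|x-y|+\sqrt s)^{-4}\le Cr^{39/10}s^{-2}.
\]
So the contribution is at most $C\mu(t)$ for $l=i$. For $l=i-1$ we have $s\ge\theta$, and it is at most $CAd$. This proves the first bound in \eqref{w0}.

For the second bound only $F_i$ needs a different estimate. By \eqref{Ubound} and \eqref{bbound}, $\|F_i\|_1\le Cd^{-3}r^{19/10}=CAd^2r^{-2}$ during the burst, which lasts a time $r^2$. Therefore $\|\D F_i(t)\|_1\le CA\omega(t)$ by \eqref{LpLq}, and \eqref{w0} is proved.

\emph{Step 3: the nonlinear terms.} We first check that
\begin{equation}\label{small}
\sup_{t\le\tau}\int_0^t\frac{\mu+\mu^2+\omega+\mu\omega}{\sqrt{t-s}}\,ds\le Cd^{1/8}.
\end{equation}
For a nonnegative $\theta$-periodic function in the numerator, the integral is bounded by the contribution of the last two steps plus $C$ times the mean of the function. For $\mu+\mu^2$ these two quantities are $O(r^{4/5})$ and $O(r^{9/5}d^{-2})$. For $\omega$ they are $O(d^2)$ and $O(d)$. For $\mu\omega\le d^2r^{-1}\mu$ they are $O(d^2r^{-1/10})$ and $O(r^{9/10})$. Now \eqref{small} follows from \eqref{param2}.

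The function $\phi(t)=\|w^1(t)\|_\infty$ is continuous, because $2\gamma<1/2$ implies that $w\otimes w$ is locally in $L^p_tL^\infty_x$ for some $p>2$. As long as $\phi\le1$, we obtain from \eqref{split}, \eqref{w0} and \eqref{small} that
\[
\phi(t)\le C\int_0^t\frac{\phi+d^{1/8}+\mu+\mu^2}{\sqrt{t-s}}\,ds\le Cd^{1/8}+C\int_0^t\frac{\phi(s)}{\sqrt{t-s}}\,ds.
\]
Hence $\phi\le Cd^{1/8}$. For small $d$ the function $\phi$ never reaches one, and
\begin{equation}\label{wsup}
\|w(t)\|_\infty\le C\big(d^{1/8}+\mu(t)\big).
\end{equation}
Thus $u$ exists up to $t_{k+1}$. Outside $E$ we have $U=0$ and $\mu\le r^{3/10}$. So \eqref{wsup} closes the induction \eqref{ind} and proves \eqref{a1}. It also gives \eqref{a3}, in view of \eqref{cost} and $\int_J\mu^4\le Cr^{8/5}d^{-2}$.

Finally, let $\psi(t)=\|w^1(t)\|_1$. By \eqref{wsup}, $|v\odot w+w\otimes w|\le C(1+\mu)|w|$. The second bound in \eqref{w0} and \eqref{small} yield
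\[
\psi(t)\le CAd^{1/8}+C\int_0^t\frac{1+\mu(s)}{\sqrt{t-s}}\,\psi(s)\,ds.
\]
By \eqref{gronwall}, $\psi\le CAd^{1/8}$. Since $\omega(\tau)\le d$, this proves \eqref{a2}.
\end{proof}

We will use Theorem \ref{t:approx} in two regimes. If $A=M$, then any bounded stress is cancelled, and the force is large. If $A=d^{34}$, then $r=d^{10}$ and
\begin{equation}\label{cheap}
\|h\|_J\le Cd^{3/2},\qquad rd^{-5}=d^5.
\end{equation}
In the second regime the force is small, and the error \eqref{a2} is still much smaller than the stress that can be cancelled. This allows an iteration.

\section{Exact tracking}\label{s:exact}

No attempt is made to optimize the exponents in this section.

\begin{theorem}[Local gluing]\label{t:local}
For $M\ge1$ and $\epsilon>0$ there is $\delta>0$ with the following property. For every $\tau\in(0,1]$ there exist a set $E\subset(0,\tau)$ with $|E|\le\epsilon$ and a force $h$ that vanishes outside $E$, with $\|h\|_{[0,\tau]}\le\epsilon$, such that the following holds. If $(v,g,S)$ is $M$-admissible on $[0,\tau]$, $u_0\in H$, and
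\[
|S(x,t)|\le\delta(\tau-t)^{681},\qquad\|u_0-v(0)\|_\infty\le\delta\tau^{681},
\]
then there is an $L^4$-solution $u$ with the force $g+h$ such that
\[
u(0)=u_0,\qquad u(\tau)=v(\tau),\qquad\|u(t)-v(t)\|_\infty\le\epsilon\quad\text{for }t\notin E.
\]
\end{theorem}

\begin{proof}
For $n\ge0$ let $s_n=\tau(1-2^{-n})$ and $\tau_n=2^{-n-2}\tau$, so that $s_{n+1}=s_n+2\tau_n$. With a large $D$ to be chosen, put
\[
d_n=1/\lceil D\tau_n^{-20}\rceil,\qquad A_n=d_n^{34}.
\]
On $[s_n,s_n+\tau_n]$ let $h$ and $E$ be given by Theorem \ref{t:approx} with the parameters $M+1$, $d_n$, $A_n$. On $[s_n+\tau_n,s_{n+1}]$ let $h=0$. By \eqref{cheap}, $\|h\|_{[0,\tau]}\le C\sum d_n^{3/2}\le CD^{-3/2}$, and $|E|\le CD^{-1/8}$. Constants in this proof depend only on $M$. We have
\begin{equation}\label{ratios}
\begin{gathered}
\tau_{n+1}A_{n+1}\ge c\,\tau_nA_n,\qquad\tau_n^{-3/2}d_n^{1/8}\le D^{-1/8}\tau_n,\\
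\delta(\tau-s_n)^{681}\le C\delta D^{34}\tau_nA_n.
\end{gathered}
\end{equation}

We construct $u$ so that $e_n=u(s_n)-v(s_n)$ satisfies
\begin{equation}\label{en}
\|e_n\|_\infty\le c_1\tau_nA_n.
\end{equation}
The constant $c_1\le1$ is chosen first, then $D$, and then $\delta$. For $n=0$ the bound holds by \eqref{ratios} if $\delta$ is small.

Assume \eqref{en}. On $[s_n,s_n+\tau_n]$ let
\[
z(t)=\Big(1-\frac{t-s_n}{\tau_n}\Big)e^{(t-s_n)\Delta}e_n.
\]
Then $(v+z,g,\tilde S)$ is $(M+1)$-admissible, where
\[
\tilde S=S+v\odot z+z\otimes z-\tau_n^{-1}\mathcal Se^{(t-s_n)\Delta}e_n.
\]
By \eqref{antidiv} and \eqref{ratios}, $|\tilde S|\le C(\delta D^{34}+c_1)A_n\le A_n$ for small $c_1$ and $\delta$. Theorem \ref{t:approx} continues $u$ to the time $s_n+\tau_n$. At that time $z=0$, and
\[
\|u-v\|_\infty\le Cd_n^{1/8},\qquad\|u-v\|_1\le CA_nd_n^{1/8}.
\]
Lemma \ref{l:stab} continues $u$ further to $s_{n+1}$ and gives
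\[
\|e_{n+1}\|_\infty\le C\tau_n^{-3/2}A_nd_n^{1/8}+C\delta(\tau-s_n)^{681}\le C(D^{-1/8}+\delta D^{34})\tau_nA_n.
\]
For large $D$ and small $\delta$ this is \eqref{en} for $n+1$. The same two results show that $\|u-v\|_\infty\le CD^{-1/8}$ on $[s_n,s_{n+1}]\setminus E$. We take $D$ so large that this bound and the bounds for $h$ and $E$ are at most $\epsilon$. None of the choices depends on $\tau$.

The solution is now defined on $[0,\tau)$. By \eqref{a3} and \eqref{cheap},
\[
\int_0^\tau\|u\|_4^4\,dt\le C\sum_n(\tau_n+d_n^5)<\infty.
\]
Hence $u$ extends to an $L^4$-solution on $[0,\tau]$, and \eqref{en} gives $u(\tau)=v(\tau)$.
\end{proof}

We can now prove the main result. Let $m=1400$.

\begin{theorem}[Universal force]\label{t:main}
Let $T,M,\epsilon>0$, and let $g$ be a smooth divergence-free force of zero mean on $[0,T]\times\T^3$, for instance $g=0$. There exist a set $E\subset(0,T)$ with $|E|\le\epsilon$ and a force
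\[
h\in L^2(0,T;V')\cap L^1(0,T;H)
\]
that vanishes outside $E$, with the following property. For every path $v\in C^1([0,T];H\cap H^m)$ with
\begin{equation}\label{path}
\|v(t)\|_{H^m}+\|\partial_tv(t)\|_{H^m}\le M\qquad\text{for all }t,
\end{equation}
the NSE with the force $g+h$ has a Leray-Hopf solution $u$ such that
\[
u(0)=v(0),\qquad u(T)=v(T),\qquad\|u(t)-v(t)\|_\infty\le\epsilon\quad\text{for }t\notin E.
\]
This solution is an $L^4$-solution. In particular, it is strongly continuous in $H$ and satisfies the energy equality between any two times.
\end{theorem}

\begin{proof}
By subdividing the interval we may assume $T\le1$. We first change $v$ near $T$ so that it solves the NSE to high order at that time. Define $p_0=v(T)$ and
\[
(j+1)p_{j+1}=\Delta p_j-\sum_{i=0}^j\PP\dv(p_i\otimes p_{j-i})+\frac{\partial_t^jg(T)}{j!},\qquad p(t)=\sum_{j=0}^{682}(t-T)^jp_j.
\]
The field $p_j$ is bounded in $H^{m-2j}\subset H^4$. With constants depending only on $M$ and $g$,
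\[
\|p(t)-v(t)\|_{H^4}\le C(T-t),\qquad\|\NS(p)(t)-g(t)\|_{H^2}\le C(T-t)^{682}.
\]
Let $\chi$ be a smooth function equal to one on $[0,1]$ and to zero on $[2,\infty)$. For $\tau<T/2$ put
\[
\tilde v=v+\chi\Big(\frac{T-t}\tau\Big)(p-v),\qquad S=\mathcal S\big(\NS(\tilde v)-g\big).
\]
The path $\tilde v$ has the same endpoints as $v$, and $|\tilde v-v|\le C\tau$. The norms $\|\tilde v\|_{H^4}$ and $\|\partial_t\tilde v\|_{H^2}$ are bounded independently of $\tau$. Hence there is $M'$, independent of $v$ and $\tau$, such that $(\tilde v,g,S)$ is $M'$-admissible and
\[
|S|\le M'\ \text{ on }[0,T],\qquad|S|\le M'(T-t)^{682}\ \text{ on }[T-\tau,T].
\]

Let $\delta$ be given by Theorem \ref{t:local} for $M'$ and $\epsilon/2$. Fix $\tau$ with $M'\tau\le\delta$ and $C\tau\le\epsilon/2$. On $[T-\tau,T]$ take $h$ and $E$ from Theorem \ref{t:local}. On $[0,T-\tau]$ take them from Theorem \ref{t:approx}, with $M'$ in place of both $M$ and $A$, and with $d$ so small that the bound $Cd^{1/8}$ there is at most $\min\{\epsilon/2,\delta\tau^{681}\}$. These choices do not depend on $v$.

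Theorem \ref{t:approx} gives a solution on $[0,T-\tau]$ that starts at $v(0)$ and ends within $\delta\tau^{681}$ of $\tilde v(T-\tau)$ in $L^\infty$. Theorem \ref{t:local} continues it to the value $\tilde v(T)=v(T)$. Outside $E$ it stays within $\epsilon/2$ of $\tilde v$, hence within $\epsilon$ of $v$.
\end{proof}

Applying the theorem to straight segments, with $M(1+2/T)$ in place of $M$, we see that one force joins any two points of the ball
\[
B_M=\{u\in H:\ \|u\|_{H^m}\le M\}.
\]

\begin{remark}
The solutions of Theorem \ref{t:main} are locally bounded away from a countable compact set of times, namely the closure of the set of starting times of the bursts. This set is the same for all of them. There is no conflict with weak-strong uniqueness, since a burst has size $t^{-1/2}$ and lies just outside the Ladyzhenskaya-Prodi-Serrin classes.
\end{remark}

\section{Uniform global attractors}\label{s:attr}

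Extending a universal force periodically gives the following.

\begin{theorem}\label{t:shift}
For all $T,M,\epsilon>0$ there exist a $T$-periodic force in $L^2_{\mathrm{loc}}(\R;V')$ and a $T$-periodic set $E\subset\R$ with $|E\cap[0,T]|\le\epsilon$ such that:
\begin{enumerate}
\item[1.] For every sequence $(u_k)_{k\in\mathbb Z}$ in $B_M$ there is a complete trajectory with $u(kT)=u_k$ for all $k$. In particular, $B_M\subset\Aw$.
\item[2.] For every $v\in C^1(\R;H\cap H^m)$ satisfying \eqref{path} there is a complete trajectory with $u(kT)=v(kT)$ for all $k$ and $\|u(t)-v(t)\|_\infty\le\epsilon$ for $t\notin E$.
\end{enumerate}
These trajectories are strongly continuous and satisfy the energy equality.
\end{theorem}

\begin{proof}
Use Theorem \ref{t:main} with $g=0$ and $M(1+2/T)$ in place of $M$, and extend $h$ and $E$ periodically. On each period apply the theorem to the segment from $u_k$ to $u_{k+1}$, or to $v$, and concatenate the solutions. The result is bounded in $H$ by the energy equality on each period. The inclusion $B_M\subset\Aw$ follows from \eqref{Aw}.
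\end{proof}

The ball $B_M$, with the topology of $H$, contains a Hilbert cube and hence a copy of every compact metric space. So every homeomorphism of a compact metric space is reproduced, at the times $kT$, by complete trajectories of this one equation. The statistics are equally undetermined: for any $u_1\in B_M$, some complete trajectory stays within $\epsilon$ of $u_1$ at all times outside $E$.

The force in Theorem \ref{t:shift} is large. The next theorem uses only a small perturbation, and it concerns all initial data in $H$.

\begin{theorem}\label{t:merge}
Let $g_0\in L^2_{\mathrm{loc}}(\R;V')$ be $T$-periodic, for instance independent of time, and let $\epsilon>0$. There is a $T$-periodic force $g$ with $\|g-g_0\|_{L^2(0,T;V')}<\epsilon$ such that:
\begin{enumerate}
\item[1.] (Exact uniform tracking) For every $R>0$ there is $t_R$ with the following property. For all $t_0\in\R$ and $u_0\in H$ with $\|u_0\|_2\le R$, there is a Leray-Hopf solution $u$ on $[t_0,\infty)$ with $u(t_0)=u_0$, satisfying \eqref{EI} from $s=t_0$, that coincides with a complete trajectory on $[t_0+t_R,\infty)$. In particular,
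\[
u(t)\in\Aw\qquad\text{for all }t\ge t_0+t_R.
\]
\item[2.] $\Aw$ contains a Hilbert cube, and so has infinite topological dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The force.} Choose a smooth $T$-periodic force $g_1$ within $\epsilon/2$ of $g_0$. All $T$-periodic forces within distance one of $g_1$ in $L^2(0,T;V')$ have a common absorbing ball $X$. By \eqref{EI}, there is $C_0$ such that their solutions in $X$ satisfy $\int\|\nabla u\|_2^2\le C_0$ over any period. Put $M_1^2=6C_0/T$.

Divide each period $[kT,(k+1)T]$ into $n$ equal cells of length $3\tau\le1$. Take $n$ so large that the strong solution with the force $g_1$ and any datum with $\|\nabla u\|_2\le M_1$ exists for the time $3\tau$, with uniform bounds. By parabolic smoothing its $H^2$ norm is at most some $M_2$ once a time $\tau$ has elapsed. We call the last third $I=[s,s+\tau]$ of a cell a \emph{window}. For $x\in H\cap H^2$ let $v^x$ be the strong solution with the force $g_1$ and $v^x(s)=x$, and put $\Phi_Ix=v^x(s+\tau)$ if it exists on $I$. Let $G_I$ be the set of $x$ for which $\|v^x\|_{H^2}\le M_2$ on $I$. This set is compact in $L^\infty$, and $\Phi_I$ is continuous on it in the same norm.

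Fix $M$ with $|g_1|\le M$ and $|v^x|\le M-1$ for all $x\in G_I$ and all $I$. Put a translate of the force of Theorem \ref{t:local} on every window, and let $h=0$ elsewhere. We choose that force so small that $\|h\|_{L^2(0,T;V')}<\min\{1,\epsilon/2\}$, and we set $g=g_1+h$. There is $\delta_1>0$ such that the following hold.
\begin{enumerate}
\item[(a)] If $x\in H$, $|v^y|\le M$ on a window $I$, and $\|x-y\|_\infty\le\delta_1$, then an $L^4$-solution with the force $g$ on $I$ leads from $x$ to $\Phi_Iy$.
\item[(b)] If a Leray-Hopf solution $u$ with the force $g$ lies in $X$ during a period, then $u(s)\in G_I$ for some window $I=[s,s+\tau]$ in that period.
\end{enumerate}
Statement (a) is Theorem \ref{t:local} for the triple $(v^y,g_1,0)$. To prove (b), note that the first thirds of the cells have total length $T/3$. So one of them contains a time at which $\|\nabla u\|_2\le M_1$ and from which \eqref{EI} holds. Since $h=0$ on the first two thirds of that cell, weak-strong uniqueness gives $u(s)\in G_I$.

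\emph{Proof of 1.} Call a Leray-Hopf solution $u$ on $[t_0,\infty)$ \emph{tame} if \eqref{EI} holds from $t_0$ and if, for every window $I=[s,s+\tau]$ with $s\ge t_0$ and $u(s)\in G_I$,
\begin{equation}\label{tame}
u(s+\tau)=\Phi_Iu(s)\quad\text{and}\quad\text{\eqref{EI} holds from the time }s+\tau.
\end{equation}
Every datum has a tame solution. Indeed, we proceed from one endpoint of a window to the next. On a window with $u(s)\in G_I$ we use (a) with $y=x$. On every other interval we use any Leray-Hopf solution for which \eqref{EI} holds from the initial time.

Suppose that the assertion fails for some $R$. After shifts by multiples of $T$, we then have data of norm at most $R$ at times $t_k\to-\infty$ for which no solution as in the statement coincides with a complete trajectory on $[T,\infty)$. Let $u_k$ be tame solutions with these data. Along a subsequence they converge to a complete trajectory $u_\infty$. For large $k$ they lie in $X$ on $[0,T]$. By (b), after passing to a further subsequence, there is one window $I=[s,s+\tau]\subset[0,T]$ with $u_k(s)\in G_I$ for all $k$.

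By compactness of $G_I$, we have $u_\infty(s)\in G_I$ and $u_k(s)\to u_\infty(s)$ in $L^\infty$. By \eqref{tame} and the continuity of $\Phi_I$,
\[
u_k(s+\tau)\to\Phi_Iu_\infty(s)=u_\infty(s+\tau)\qquad\text{strongly in }H.
\]
We can therefore pass to the limit in \eqref{EI} from the time $s+\tau$, and $u_\infty$ satisfies it from that time. Fix $k$ with $\|u_k(s)-u_\infty(s)\|_\infty\le\delta_1$. Follow $u_k$ up to the time $s$, then the solution given by (a) from $u_k(s)$ to $\Phi_Iu_\infty(s)$, and then $u_\infty$. This is a Leray-Hopf solution with the $k$-th datum that coincides with $u_\infty$ on $[T,\infty)$, a contradiction. The last claim in 1 follows from \eqref{Aw}.

\emph{Proof of 2.} Take a complete trajectory $u$ and, by (b), a window $I$ with $x=u(s)\in G_I$. Let $\mathcal C\subset H\cap H^2$ be a Hilbert cube in a small $H^2$-neighborhood of $x$. Then (a) applies to $x$ and every $y\in\mathcal C$. So $u|_{(-\infty,s]}$ can be continued to a complete trajectory through $\Phi_Iy$, and $\Phi_I\mathcal C\subset\Aw$. The map $\Phi_I$ is continuous on $\mathcal C$, and it is injective by backward uniqueness for strong solutions \cite{BT73}. Hence $\Phi_I\mathcal C$ is a Hilbert cube, in the strong and in the weak topology.
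\end{proof}

\begin{remark}
Consider the family of all Leray-Hopf solutions that merge with a complete trajectory within the time given by Theorem \ref{t:merge}. It contains a solution for every initial time and datum, and it contains the restrictions of all complete trajectories. By \eqref{Aw}, $\Aw$ is therefore the minimal strongly closed set that attracts this family uniformly in the norm of $H$. So for this family $\Aw$ is a strong uniform global attractor, and the strong uniform tracking property of \cite{CL14} holds with zero error. No continuity of the trajectories is assumed, and we do not claim that $\Aw$ is strongly compact.
\end{remark}

\section{Open problems}\label{s:OP}

Theorem \ref{t:merge} selects solutions, and it gives no information on the strong convergence of the others.

\begin{open}
Is there a dense set of periodic forces for which $\Aw$ attracts all Leray-Hopf solutions strongly?
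\end{open}

The exponent $m$ in Theorem \ref{t:main} comes from the smallness of the stress that a small force can cancel in Theorem \ref{t:approx}, and it is far from optimal.

\begin{open}
For which $m\ge0$ does every ball of $H\cap H^m$ admit a universal force?
\end{open}

Finally, our forces are singular at the beginning of each burst. Solutions with a smooth force can branch only after a singularity has formed. Such singularities were announced by OpenAI for time-dependent smooth forces (see \cite{LR26} for a simplified proof), and to our knowledge none is known on $\T^3$ for a steady force.

\begin{open}
Can a universal force be smooth? Can the weak global attractor for a time-independent force in $V'$ have infinite dimension?
\end{open}

\end{document}
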